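\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bc}{\mathbf c}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\title[Boundaries of Siegel balls]
{Resonances and boundaries of Siegel balls\\ for complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use resonances of high order to prove that the boundary of the Siegel ball of a
volume-preserving quadratic complex H\'enon map need not be locally connected, and hence
need not be a topological manifold. This answers a question of Herman in the negative.

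For Diophantine multipliers, we show that the boundary is never a $C^\infty$ manifold.
\end{abstract}
\maketitle

\section{Introduction}

For $\alpha\in\TT^2=\RR^2/\ZZ^2$ put $\lambda_j=e^{2\pi i\alpha_j}$, and let
\[
H_\alpha(x,y)=\bigl(x^2+(\lambda_1+\lambda_2)x-\lambda_1\lambda_2\,y,\ x\bigr).
\]
This quadratic H\'enon map preserves volume, and fixes the origin with multipliers
$\lambda_1$ and $\lambda_2$. We will always have $\lambda_1\neq\lambda_2$, and will work in
the coordinates $z=(z_1,z_2)$ given by $(x,y)=(\lambda_1z_1+\lambda_2z_2,\,z_1+z_2)$. In them,
\[
H_\alpha(z)=\Lambda_\alpha z+\frac{(\lambda_1z_1+\lambda_2z_2)^2}{\lambda_1-\lambda_2}\,(1,-1),
\qquad \Lambda_\alpha z=(\lambda_1z_1,\lambda_2z_2).
\]
We denote by $K_\alpha$ the compact set of points whose full orbit is bounded.

Write $|n|=|n_1|+|n_2|$ for $n\in\ZZ^2$, and $\langle x\rangle$ for the distance from $x$ to
$\ZZ$. The parameter $\alpha$ is {\it non-resonant} if $\langle n\cdot\alpha\rangle>0$ for all
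$n\ne0$. It is {\it Diophantine} if $\langle n\cdot\alpha\rangle\geq\gamma|n|^{-\tau}$ for some
$\gamma,\tau>0$ and all $n\neq 0$. We call it {\it typical} if one can take $\tau=3$; almost
every $\alpha$ is typical.

For a non-resonant $\alpha$ there is a unique formal series $\Phi_\alpha(z)=z+O(z^2)$ with
\[
H_\alpha\circ\Phi_\alpha=\Phi_\alpha\circ\Lambda_\alpha .
\]
Let $D_\alpha$ be its open domain of convergence. By Siegel's theorem (see \cite{Ze}),
$D_\alpha\neq\emptyset$ for Diophantine $\alpha$. Whenever $D_\alpha\neq\emptyset$, the map
$\Phi_\alpha$ is a biholomorphism from $D_\alpha$ onto the component $\Omega_\alpha$ of the
interior of $K_\alpha$ which contains $0$ (Lemma~\ref{lem:ball}). This bounded Fatou component
is called the {\it Siegel ball} of $H_\alpha$.

Herman \cite{He2} raised the question of whether $\partial\Omega_\alpha$ is a manifold, either
in the topological or in the $C^\infty$ sense. Our main result is:

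\begin{thmx}\label{thm:A}
For a dense set of non-resonant $\alpha\in\TT^2$, the domain $D_\alpha$ is a round ball, and
neither $\overline{\Omega}_\alpha$ nor $\partial\Omega_\alpha$ is locally connected.
\end{thmx}

\noindent
For these parameters $\partial\Omega_\alpha$ is not a topological manifold, and $\Phi_\alpha$
has no continuous extension to the closed ball. Smoothness fails for almost every parameter:

\begin{thmx}\label{thm:B}
If $\alpha$ is Diophantine, then $\partial\Omega_\alpha$ is not a $C^\infty$ submanifold of
$\CC^2$.
\end{thmx}

The parameters in Theorem~\ref{thm:A} are extremely close to resonances. We do not know whether
they can be made to satisfy the Brjuno condition. In particular, we do not decide whether
$\partial\Omega_\alpha$ is a topological manifold for Diophantine $\alpha$.

For comparison, the Siegel disk of a quadratic polynomial is a Jordan domain for almost every
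rotation number \cite{PZ}, and its boundary can be $C^\infty$ \cite{ABC}. Ch\'eritat \cite{Ch}
obtained non-locally connected boundaries for holomorphic germs, where infinitely many
coefficients are free. In two variables, rotation domains were studied in \cite{BS}, and those
of rank two are biholomorphic to Reinhardt domains \cite{BBD}. Krikorian \cite{Kr} constructed
rotation domains without a fixed point. The work on boundaries that we know of concerns
one-dimensional invariant disks: see \cite{YY} for dissipative maps and \cite{Ta} for
conservative ones.

As in \cite{AK} and \cite{ABC}, we reach our parameters by a sequence of perturbations, each of
which lands very near a resonance. As in \cite{BC}, we compare the perturbed map with the flow
of a monomial vector field. The new feature is that preservation of volume forces this flow to
be a shear, which folds a thin layer of the Siegel ball.

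To state this precisely, we need some notation. For $a,z\in\CC^2$ we write
$az=(a_1z_1,a_2z_2)$ and $e^a=(e^{a_1},e^{a_2})$. We let $B_r$ be the open Euclidean ball of
radius $r$ about $0$, and $T_p$ the torus $\{|z_1|=|p_1|,\ |z_2|=|p_2|\}$. A set is
{\it Reinhardt} if it is a union of such tori. All bidisks are centered at $0$.
A {\it direction} is a pair $\nu$ of positive numbers with $\nu_1+\nu_2=1$. We associate with it
\begin{equation}\label{eq:dir}
|z^\nu|=|z_1|^{\nu_1}|z_2|^{\nu_2},\quad v=(\nu_2,-\nu_1),\quad \beta=\nu_1-\nu_2,\quad
\psi(\omega)=-\frac{\log(1-\beta\omega)}{\beta},
\end{equation}
where $\psi(\omega)=\omega$ if $\beta=0$.

\begin{thmx}\label{thm:C}
Let $\alpha$ be typical, let $C\subset D_\alpha$ be a compact Reinhardt neighborhood of $0$, let
$\nu$ be a direction, and let $0<\rho\leq1/5$. Denote by $\Sigma$ the subset of $C$ on which
$|z^\nu|$ is maximal, and suppose that
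\[
C^\sharp=C\cup\{ze^{\psi(\omega)v}:\ z\in\Sigma,\ |\omega|\leq\rho\}\subset D_\alpha .
\]
Then there exist a neighborhood $V$ of $C$, typical parameters $\alpha_j\to\alpha$, numbers
$s_j>1$ tending to $1$, and monomials $w_j(z)=c_jz^{k_j}$ with the following properties:
\begin{itemize}
\item[(I)] $|k_j|\to\infty$, $k_j/|k_j|\to\nu$, and $\max_{s_jC}|w_j|=\rho$;
\item[(II)] the set $V_j=V\cap\{|w_j|\leq\rho\}$ lies in $D_{\alpha_j}$, and its image under
$h_j(z)=ze^{\psi(w_j(z))v}$ lies in a compact subset of $D_\alpha$ independent of $j$;
\item[(III)] $\sup_{V_j}|\Phi_{\alpha_j}-\Phi_\alpha\circ h_j|\to0$.
\end{itemize}
\end{thmx}

\noindent
Observe that, by (I),
\begin{equation}\label{eq:layer}
w_j\to0\ \text{ locally uniformly on }\ \{|z^\nu|<\max\nolimits_C|z^\nu|\}.
\end{equation}

Theorem~\ref{thm:B} is proved in \S\ref{sec:normal}, and Theorem~\ref{thm:C} in
\S\ref{sec:C}. We deduce Theorem~\ref{thm:A} in \S\ref{sec:A}. The shears used there become
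very small, but each is placed where the preceding one magnifies it. As a result, all the folds
have a definite size in the dynamical space.

\section{Taylor coefficients and resonant circles}

Let $u=\sum u_kz^k$ be the $y$-coordinate of $\Phi_\alpha$. Its $x$-coordinate is
$u\circ\Lambda_\alpha$. With $e_1=(1,0)$ and $e_2=(0,1)$, the conjugacy equation gives
$u_{e_1}=u_{e_2}=1$ and, for $|k|\geq2$,
\begin{equation}\label{eq:rec}
d_ku_k=\sum_{i+j=k}u_iu_j,\qquad
d_k=\lambda^{-k}(\lambda^k-\lambda_1)(\lambda^k-\lambda_2).
\end{equation}
Thus each Taylor coefficient of $\Phi_\alpha$ is continuous at every non-resonant $\alpha$.
The following lemma is standard.

\begin{lem}\label{lem:ball}
We have $|x|,|y|\leq4$ on $K_\alpha$. If $\alpha$ is non-resonant and $D_\alpha\neq\emptyset$,
then $\Phi_\alpha:D_\alpha\to\Omega_\alpha$ is a biholomorphism with Jacobian $1$ and bounded
inverse, and $|u_kz^k|\leq4$ on $D_\alpha$ for every $k$.
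\end{lem}

\begin{proof}
Along an orbit, $y_n^2=y_{n+1}+\lambda_1\lambda_2y_{n-1}-(\lambda_1+\lambda_2)y_n$. If
$S=\sup|y_n|$ is finite, then $S^2\leq4S$, which proves the first claim.

Drop the index $\alpha$. The Jacobian of $\Phi=\sum\Phi_kz^k$ is $\Lambda$-invariant, hence
equal to $1$. So $\Phi(D)$ is an open connected subset of $K$, and lies in $\Omega$. The averages
$\frac1n\sum_{j<n}\Lambda^{-j}H^j$ are uniformly bounded on $\Omega$ and tend to $\Phi^{-1}$ near
$0$. They therefore converge on $\Omega$ to a bounded map $\Psi$ with Jacobian $1$. For the same
reason, $\frac1n\sum_{j<n}\lambda^{-jk}H^j\to\Phi_k\Psi^k$ on $\Omega$. Hence the terms
$\Phi_kz^k$ are uniformly bounded on the open set $\Psi(\Omega)$, and $\Psi(\Omega)\subset D$. By
the identity theorem, $\Phi$ and $\Psi$ are mutually inverse. The last claim is Cauchy's
inequality.
\end{proof}

Let $m=(m_1,m_2)$ have coprime entries $m_1,m_2\geq2$, and put $M=|m|$. The {\it resonant circle}
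$\Gamma_m=\{\alpha:\langle m\cdot\alpha\rangle=0\}$ is parametrized by
$\lambda=(t^{m_2},t^{-m_1})$, $|t|=1$. Consider the box of indices $0\leq k_1\leq m_1+1$,
$0\leq k_2\leq m_2$. Among those with $|k|\geq2$, the divisor $d_k$ vanishes identically on
$\Gamma_m$ only for $k=m+e_1$. The obstruction to solving \eqref{eq:rec} at this index,
\[
R_m=\sum_{i+j=m+e_1}u_iu_j,
\]
is therefore a well-defined rational function of $t$.

\begin{lem}\label{lem:pole}
The function $R_m$ is not identically zero.
\end{lem}

\begin{proof}
Put $N=m_1m_2+m_1+m_2$. We will show that $R_m$ has a pole at $t_0=e^{2\pi i/N}$. With
$E=m_2k_1-m_1k_2$ and $\zeta=-e^{\pi i(m_2-m_1)/N}$, we have
\[
d_k(t_0)=4\zeta\,\sin\frac{\pi(E-m_2)}N\,\sin\frac{\pi(E+m_1)}N .
\]
In the box, $-N<E-m_2<N$ and $-N<E+m_1\leq N$. So, apart from $e_1$, $e_2$ and $m+e_1$, the only
index with $d_k(t_0)=0$ is $k^*=(m_1+1,0)$. Moreover, the two sines have the same sign, and
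$d_k(t_0)/\zeta>0$, for the indices
\[
(i,0),\ 2\leq i\leq m_1;\qquad (0,i),\ 2\leq i\leq m_2;\qquad (m_1+1,j),\ 1\leq j<m_2 .
\]

By \eqref{eq:rec}, modulo functions regular at $t_0$ we have $u_{(m_1+1,j)}=\ell_ju_{k^*}$ for
$0\le j<m_2$, and $R_m=\ell\,u_{k^*}$, where
\[
\ell_0=1,\qquad d_{(m_1+1,j)}\,\ell_j=2\sum_{i=1}^ju_{(0,i)}\ell_{j-i},\qquad
\ell=2\sum_{i=1}^{m_2}u_{(0,i)}\ell_{m_2-i}.
\]
By induction, the numbers $\zeta^{i-1}u_{(i,0)}$ for $i\leq m_1$, $\zeta^{i-1}u_{(0,i)}$ for
$i\leq m_2$, and $\zeta^j\ell_j$ for $j<m_2$ are positive at $t_0$. Hence there is no
cancellation at $t_0$ in the sum defining $\ell$, nor in the sum \eqref{eq:rec} for $k=k^*$.
Thus $\ell(t_0)\neq0$, and $u_{k^*}$ has a pole at $t_0$.
\end{proof}

\begin{lem}\label{lem:star}
Suppose that $\langle n\cdot\alpha\rangle\geq\gamma|n|^{-3}$ for all $n\neq0$. If $M$ is large,
then there is $\alpha^*\in\Gamma_m$ such that $|\alpha^*-\alpha|<M^{-1/10}$,
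\[
|R_m(\alpha^*)|\geq e^{-M^{3/2}},\quad\text{and}\quad
\langle n\cdot\alpha^*\rangle\geq\tfrac\gamma2|n|^{-14}\ \text{ for }n\notin\ZZ m.
\]
\end{lem}

\begin{proof}
We use the normalized length on $\Gamma_m$. The function $R_m$ is a non-zero Laurent polynomial
with integer coefficients, divided by a product of factors $t^n-1$. By Jensen's formula,
$\int\log|R_m|\geq0$.

Let $d(t)$ be the minimum of $1$ and of the numbers $|d_k|$ used in computing $R_m$. Comparison
of \eqref{eq:rec} with the Catalan recursion gives $|R_m|\leq8^{M+1}d^{-M}$. The function
$d^{-1/4}$ is bounded by $1$ plus a sum of $O(M^2)$ functions $|t^n-1|^{-1/2}$ with $n\neq0$.
By concavity of the logarithm, $\int\log(1/d)=O(\log M)$. Hence the positive part of
$\log|R_m|$ has integral $O(M\log M)$, and then so does the negative part. It follows that
$|R_m|\geq e^{-M^{3/2}}$ outside a set of measure $O(M^{-1/2}\log M)$.

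Put $r=M^{-1/10}$. The strands of $\Gamma_m$ are $O(1/M)$ apart, so its part within distance $r$
of $\alpha$ has measure comparable to $r^2=M^{-1/5}$. On this part the required inequality holds
for $|n|\leq N_0=(\gamma/2r)^{1/4}$. Every $n\notin\ZZ m$ defines a non-trivial character of
$\Gamma_m$. So the remaining $n$ exclude a set of measure at most
$\sum_{|n|>N_0}\gamma|n|^{-14}=O(r^3)$. Both exceptional sets have measure $o(r^2)$.
\end{proof}

\section{Normal forms on Reinhardt domains}\label{sec:normal}

The estimates in the first two parts of this section are versions of classical ones
(cf.\ \cite{Ne,Ze}). We give the proofs since we need uniformity in the domain.

A domain is {\it $L$-regular} if it has the form $U=\{G<1\}$, where $G$ is a non-decreasing
function of $|z_1|$ and $|z_2|$ which is homogeneous of degree one, $L$-Lipschitz, and at least
$|z|/L$. A finite union of bidisks is $L$-regular for some $L$. A holomorphic function on a
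regular domain is the sum of its Taylor series. We write $\|\cdot\|_U$ for the uniform norm.

Let $\cL$ be either $\{0\}$ or $\ZZ m$. For $g:U\to\CC^2$ with $g=O(z^2)$, we write $g=g'+g''$,
where the {\it resonant part} $g''$ consists of the monomials $z^ke_j$ with $k-e_j\in\cL$. It is
the average of $t^{-1}g(tz)$ over the group of rotations $t$ annihilated by $\cL$. Hence
$\|g''\|_U\leq\|g\|_U$ and $\|g'\|_U\leq2\|g\|_U$. If $\cL=\{0\}$, then $g''=0$.

We say that $T$ {\it conjugates $f$ to $\tilde f$} if $T(z)=z+O(z^2)$ and
$f\circ T=T\circ\tilde f$ near $0$.

\subsection{Removing non-resonant terms: one step}

Let $U$ be $L$-regular and $\Lambda=\Lambda_\alpha$. Assume that $0<\kappa\leq1$ and
\[
\langle n\cdot\alpha\rangle\geq\kappa|n|^{-\tau}\ \text{ for }n\notin\cL .
\]
Let $\sigma>0$ be small in terms of $L$ and $\tau$ only, and put
$Q=\kappa^{-1}\sigma^{-\tau-10}$.

\begin{lem}\label{lem:step}
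Suppose that $g=O(z^2)$ and $Q\|g\|_U\leq1$. Then there is a map
$\id+\xi:(1-\sigma)U\to U$ conjugating $\Lambda+g$ to $\Lambda+g^+$, where on $(1-\sigma)U$
\[
|\xi|\leq\sigma^7Q\|g'\|_U,\qquad |g^+-g''|\leq\tfrac18Q\|g\|_U\|g'\|_U .
\]
If $g'=O(z^d)$, then $\xi=O(z^d)$ and $g^+-g''=O(z^{d+1})$.
\end{lem}

\begin{proof}
Solve $\xi\circ\Lambda-\Lambda\xi=g'$ term by term. By Cauchy's inequality, on $(1-\sigma/4)U$ we
have $|\xi|=O(\kappa^{-1}\sigma^{-\tau-2}\|g'\|_U)$, and so $|\xi|\leq\sigma^7Q\|g'\|_U$. Since
$G$ is Lipschitz, on $(1-\sigma/2)U$ we get
\[
|D\xi|\leq\sigma^5Q\|g'\|_U\leq2\sigma^5,\qquad |Dg|\leq\sigma^{-2}\|g\|_U .
\]
For $z\in(1-\sigma)U$, the balls of radius $\sigma^2$ about $z$ and $\Lambda z$ lie in
$(1-\sigma/2)U$. The conjugacy equation for $y=g^+(z)$ reads
\[
y=g''(z)+\bigl[g(z+\xi(z))-g(z)\bigr]-\bigl[\xi(\Lambda z+y)-\xi(\Lambda z)\bigr].
\]
On the ball $|y|\leq2\|g\|_U$, the two brackets add up to at most $3\sigma^5Q\|g\|_U\|g'\|_U$,
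and the right-hand side is a contraction of this ball. Its fixed point is holomorphic in $z$.
The orders of vanishing are read off from the same equation.
\end{proof}

\subsection{Removing non-resonant terms: iteration}

\begin{prop}\label{prop:kam}
Let $g=O(z^2)$ be holomorphic on $U$.
\begin{itemize}
\item[(i)] Suppose that $J\geq1$ is an integer and $J^{\tau+10}Q\|g\|_U\leq1/4$. Then a map
$T:(1-\sigma)U\to U$ conjugates $\Lambda+g$ to $\Lambda+\tilde g$, where $\tilde g'=O(z^{J+2})$
and, on $(1-\sigma)U$,
\[
|T-\id|\leq J^{\tau+10}Q\|g\|_U,\quad|\tilde g|\leq2\|g\|_U,\quad
|\tilde g'|\leq2\cdot8^{-J}\|g\|_U .
\]
\item[(ii)] Suppose that $\cL=\{0\}$ and that $Q\|g\|_U$ is small in terms of $\tau$. Then a map
$T:(1-\sigma)U\to U$ with $|T-\id|=O(Q\|g\|_U)$ conjugates $\Lambda+g$ to $\Lambda$.
\end{itemize}
\end{prop}

\begin{proof}
All the domains below are $2L$-regular.

(i) Apply Lemma~\ref{lem:step} $J$ times, with $\sigma/J$ in place of $\sigma$. As long as
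$\|g_i\|\leq2\|g\|_U$, we have $\|g_{i+1}-g_i''\|\leq\|g_i'\|/16$. Therefore
$\|g'_{i+1}\|\leq\|g_i'\|/8$ and $\|g_{i+1}\|\leq\|g_i\|+\|g_i'\|/16$. The claims follow by
induction.

(ii) Use $\sigma_i=2^{-i-1}\sigma$ at step $i\geq0$, and let $Q_i$ be the corresponding constant.
The numbers $x_i=Q_i\|g_i\|$ satisfy $x_{i+1}\leq2^{\tau+10}x_i^2$, so $x_i\leq2^{-i}x_0$. The
composed changes of variables map $(1-\sigma)U$ into $U$ and stay within $2x_0$ of the identity.
Their Taylor coefficients stabilize, so they converge. The limit takes values in $U$, because
the first change of variables maps into a compact subset of $U$.
\end{proof}

\subsection{Diophantine Siegel balls are not smoothly bounded}

We will use the following consequence of Kohn's subelliptic estimates (see \cite{Be2,Bo}).
{\it Let $\Omega$ be a bounded pseudoconvex domain with $C^\infty$ boundary. Then the Bergman
projection of a function in $C_c^\infty(\Omega)$ is $C^\infty$ up to the boundary near every
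strongly pseudoconvex point.} Its use below follows Bell \cite{Be1}. The last step of the proof
is modelled on a familiar one-dimensional argument (cf.\ \cite{He1}).

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Drop the index $\alpha$, put $\Psi=\Phi^{-1}$, and suppose that $\partial\Omega$ is a $C^\infty$
submanifold. As a component of the interior of $K$, the domain $\Omega$ is the interior of its
closure. So $\partial\Omega$ is a hypersurface, with $\Omega$ on one side. The domain $\Omega$ is
pseudoconvex, because $D$ is.

Let $\chi\geq0$ be a non-zero radial function in $C^\infty_c(D)$. Recall that $\Phi$ has Jacobian
$1$, and that monomials are orthogonal on $D$. So for every square integrable holomorphic $F$,
both $\int_\Omega F\overline{\Psi}_j$ and $\int_\Omega F\overline{\Psi}_j\,\chi(\Psi)$ are fixed
positive multiples of $\partial_j(F\circ\Phi)(0)$. Thus $\Psi_j$ is a multiple of the Bergman
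projection of $\Psi_j\,\chi(\Psi)$.

The boundary is strongly pseudoconvex near its point farthest from $0$. There $\Psi$ extends
smoothly, and the extension is a local diffeomorphism. Choose such a boundary point whose image
$q\in\partial D$ is off the axes. Since $D$ is logarithmically convex, near $q$ it is one side of
a topological hypersurface, which must be the image of $\partial\Omega$. So all derivatives of
$\Phi$ are bounded in $D$ near $q$. The $\Lambda$-orbit of $q$ is dense in $T_q$, and
$\Phi\circ\Lambda^n=H^n\circ\Phi$. By compactness, the derivatives are bounded near all of
$T_q$. Hence $|\Phi_kq^k|$ decays faster than any power of $|k|$.

Let $P$ be the bidisk with vertex $q$, and $\Phi^{(n)}$ the Taylor polynomial of degree $n$. On
$(1+2/n)P$, the maps $\Phi^{(n)}$ are uniformly bounded in $C^2$. The polynomials
\[
\det D\Phi^{(n)}-1\quad\text{and}\quad H\circ\Phi^{(n)}-\Phi^{(n)}\circ\Lambda
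\]
are quadratic in the $\Phi_k$, and have only terms of degree between $n$ and $2n$. So on the same
bidisk they decay faster than any power of $n$. By the inverse function theorem,
$H\circ\Phi^{(n)}=\Phi^{(n)}\circ(\Lambda+g)$ on $(1+1/n)P$, where $g=O(z^2)$ has the same decay.
Apply Proposition~\ref{prop:kam}(ii) with $\sigma=1/2n$. For large $n$, it shows that
$\Phi=\Phi^{(n)}\circ T$ converges on a bidisk containing $q$. This contradicts $q\in\partial D$.
\end{proof}

\section{Proof of Theorem C}\label{sec:C}

Let $m$ run through a sequence of vectors with coprime entries such that $M=|m|\to\infty$ and
$m/M\to\nu$. We will construct one parameter for each large $m$. Constants, including the
positive constants denoted by $c$, do not depend on $m$. A quantity is {\it negligible} if it is
$O(M^{-n})$ for every $n$. We fix $\tau=50$, let $\gamma\leq 1$ be a Diophantine constant of
$\alpha$ for the exponent $3$, and take $\cL=\ZZ m$ until the last step.

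Choose a finite union of bidisks $U$ with $C^\sharp\subset U\Subset D_\alpha$. To {\it shrink}
$U$ means to replace it with $(1-\sigma_0)U$. This will be done a bounded number of times, and we
fix $\sigma_0$ so small that $U$ always contains $C^\sharp$.

\subsection{A normal form at the resonant parameter}

Take $\alpha^*$ from Lemma~\ref{lem:star}. On $U$,
\[
\Phi_\alpha^{-1}\circ H_{\alpha^*}\circ\Phi_\alpha=\Lambda_{\alpha^*}+O(M^{-1/10}).
\]
Apply Proposition~\ref{prop:kam}(i) with $\kappa=\gamma/2$, $\sigma=\sigma_0$ and
$J=\lfloor M^{1/1000}\rfloor$. The change of variables tends to the identity, and the
non-resonant part becomes negligible. The resonant part is $O(z^{M+1})$, so by the Schwarz lemma
it too is negligible after we shrink $U$. We can therefore apply the proposition again, this time
with $J=M^2$.

After shrinking $U$, we have a map $T$ which tends to the identity, with its derivatives, on a
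fixed neighborhood of $\overline U$, and has the following property. For parameters $\alpha'$
near $\alpha$ put
\[
f_{\alpha'}=(\Phi_\alpha\circ T)^{-1}\circ H_{\alpha'}\circ(\Phi_\alpha\circ T):U\to\CC^2 .
\]
This family is uniformly Lipschitz in $\alpha'$. Then $f_{\alpha^*}=\Lambda_{\alpha^*}+g$, where
$\|g\|_U$ is negligible, $\|g'\|_U\leq e^{-M^2}$, and $g'=O(z^{M+2})$. Write
\[
g''(z)=\Lambda_{\alpha^*}\sum_{i\geq1}z^{im}\,a^{(i)}z,\qquad a^{(i)}\in\CC^2 .
\]
Up to degree $M$, the coefficients of $\Phi_\alpha\circ T$ are given by \eqref{eq:rec} at
$\alpha^*$. Compare the coefficients of $z^{m+e_1}$ in the first component of the conjugacy
equation. With $\lambda^*$ denoting the multipliers at $\alpha^*$, this gives
\begin{equation}\label{eq:first}
a_1^{(1)}=R_m(\alpha^*)/(\lambda^*_1-\lambda^*_2).
\end{equation}

\subsection{One resonant monomial dominates}

Put $\mu=\max_C|z^m|$. Then $\mu\geq e^{-O(M)}$, and the maximum is attained at a definite
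distance from the axes. From \eqref{eq:first} and Cauchy's inequality on $U$ we obtain
\[
|a^{(1)}|\mu\geq e^{-2M^{3/2}},\qquad|a^{(i)}|\mu^i\leq e^{-ciM}\quad(i\geq1).
\]
Consider the convex function
\[
\varphi(x)=\max_i\bigl(\log(|a^{(i)}|\mu^i)+ix\bigr),\qquad1\leq x\leq M^{3/4}.
\]
Only indices $i=O(M^{1/2})$ can realize the maximum. Hence a single index $i_0$ realizes it on an
interval $[x_0-\Delta,x_0+\Delta]$ with $\Delta\geq cM^{1/4}$. For $|x-x_0|\leq1$, the $i$-th
term is then smaller than the $i_0$-th by at least $|i-i_0|(\Delta-1)$. Set
\[
k=i_0m,\qquad a=a^{(i_0)},\qquad s=e^{x_0/M},\qquad
\epsilon=|a|\max_{sC}|z^k|=e^{\varphi(x_0)} .
\]
We have $s\to1$, $|k|=O(M^{3/2})$, and $e^{-2M^{3/2}}\leq\epsilon\leq e^{-cM}$.

We write $\approx$ for equality up to $\epsilon$ times a negligible quantity. By the above,
\begin{equation}\label{eq:model}
g''(z)\approx\Lambda_{\alpha^*}z^k\,az\quad\text{on}\quad W=U\cap\{|a||z^k|<2\epsilon\},
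\end{equation}
while $g'\approx0$ on $U$.

The domains $W$ are $L$-regular with $L$ independent of $m$. Indeed, if $U=\{G<1\}$, then $W$ is
defined by the maximum of $G$ and $(|a||z^k|/2\epsilon)^{1/|k|}$. Where the second function is
the larger one, both $|z_j|/|z|$ are bounded below, and so its gradient is bounded.

\begin{lem}\label{lem:div}
We have $k\cdot a+a_1+a_2=o(|a|)$.
\end{lem}

\begin{proof}
The function $\ell=\log\det DT$ tends to $0$ with its derivatives. Since $H_{\alpha^*}$ and
$\Phi_\alpha$ have constant Jacobians,
\[
\log\bigl(\det Df_{\alpha^*}/\lambda^*_1\lambda^*_2\bigr)=\ell-\ell\circ f_{\alpha^*}.
\]
Let $z\in sC$ satisfy $|a||z^k|=\epsilon$. Its distance to $\partial W$ is at least $c/|k|$, so
\eqref{eq:model} can be differentiated at $z$. The identity becomes
\[
z^k(k\cdot a+a_1+a_2)=\ell(z)-\ell(\Lambda_{\alpha^*}z)+o(\epsilon).
\]
Average it over the rotations $t$ with $t^m=1$. This group preserves $z^k$ and contains
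$\Lambda_{\alpha^*}$, so the terms with $\ell$ cancel.
\end{proof}

In particular, $\nu\cdot a=o(|a|)$. Putting $b=a_1-a_2$ and recalling \eqref{eq:dir}, we conclude
that
\[
v_m:=a/b\to v,\qquad\beta_m:=k\cdot v_m\to-(v_1+v_2)=\beta .
\]

\subsection{Moving off the resonance}

Put $\delta=\epsilon/(2\pi\rho|v_m|)$; this number is comparable to $\epsilon$. We claim that
there is a typical $\alpha'$ with $|\alpha'-\alpha^*|\leq2\delta$ and
$k\cdot(\alpha'-\alpha^*)=\delta(1+o(1))$, such that
\begin{equation}\label{eq:dioph}
\langle n\cdot\alpha'\rangle\geq\frac\gamma4|n|^{-50}\ \ (n\notin\ZZ m),\qquad
\langle n\cdot\alpha'\rangle\geq\frac\delta{|k|}|n|^{-50}\ \ (n\neq0).
\end{equation}
The first two conditions hold on a disk of radius $\delta/(M|k|)$. On this disk,
\eqref{eq:dioph} holds for $|n|\leq\delta^{-1/16}$. For $n\notin\ZZ m$ this follows from
Lemma~\ref{lem:star}. For $n=im$ it follows from
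$n\cdot(\alpha'-\alpha^*)=(i/i_0)\,\delta(1+o(1))$. The remaining $n$ exclude a subset of $\TT^2$
of area $O(\delta^3)$, which is much less than the area of the disk. The claim follows.

From now on $\Lambda=\Lambda_{\alpha'}$. Write $f_{\alpha'}=\Lambda+\tilde g$. Then
$\tilde g-g=O(\delta)$ on $U$. So $\tilde g$ is negligible, and $\tilde g'=O(\delta)$. Apply
Lemma~\ref{lem:step} with $\kappa=\gamma/4$ and $\sigma=\sigma_0$. It gives a map
$T_1=\id+O(\delta)$ conjugating $f_{\alpha'}$ to a map $\hat f\approx\Lambda+\tilde g''$. The
difference $\tilde g''-g''$ is $O(\delta)$ and vanishes to order $M+1$. After shrinking $U$ for
the last time, we thus have $\tilde g''\approx g''$.

Put
\[
\theta=2\pi i\,k\cdot(\alpha'-\alpha^*),\qquad w(z)=bz^k/\theta .
\]
Then $w\circ\Lambda=e^\theta w$, and by \eqref{eq:model},
\begin{equation}\label{eq:hatf}
\hat f(z)\approx\Lambda\bigl(z+\theta\,w(z)\,v_mz\bigr)\quad\text{on}\quad
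W=U\cap\{|w|<2\rho(1+o(1))\}.
\end{equation}
Also $\max_{sC}|w|=\rho(1+o(1))$. We make this maximum equal to $\rho$ by multiplying $s$ by
$1+o(1/|k|)$. Since $x_0\geq1$, we still have $s>1$. This gives (I).

\subsection{The linearizing map is close to a shear}

Let $\psi_m$ be defined as $\psi$, with $\beta_m$ in place of $\beta$, and put
$h(z)=ze^{\psi_m(w(z))v_m}$. A direct computation gives
\[
w\circ h=\frac w{1-\beta_mw}=w\,\psi_m'(w),\qquad h^{-1}(z)=ze^{\psi_m(-w(z))v_m}.
\]
On bounded subsets of $\{|w|\leq1/2\}$, the derivatives of $h$ and $h^{-1}$ are $O(|k|)$.

Choose $\rho_1\in(\rho,5\rho/4]$ and a finite union of bidisks $V'$, with $C\subset V'\Subset U$,
such that
\[
ze^{\psi(\omega)v}\in U\quad\text{whenever}\quad
z\in\overline{V'},\ \ |z^\nu|=\max\nolimits_C|z^\nu|,\ \ |\omega|\leq\rho_1 .
\]
This is possible since $C^\sharp\subset U$: as $V'$ decreases to the union of the closed bidisks
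with vertices in $C$, the points $z$ in question approach $\Sigma$. These choices do not depend
on $m$. The domains $W'=V'\cap\{|w|<\rho_1\}$ are uniformly regular, for the same reason as $W$.

Any limit of points of $W'$, as $M\to\infty$, satisfies $|z^\nu|\leq\max_C|z^\nu|$. Treating the
case of strict inequality by \eqref{eq:layer}, we see that $h(W')$ lies in a fixed compact subset
of $U$ for large $M$. Moreover, $|w\circ h|\leq\frac43\rho_1\leq\frac53\rho\le\frac13$ on $W'$.
Hence $h(W')\subset W$. On $W'$ we have
\[
\psi_m(e^\theta w)=\psi_m(w)+\theta\,w\circ h+O(\epsilon^2).
\]
Together with \eqref{eq:hatf}, this gives $h\circ\Lambda\approx\hat f\circ h$. Therefore
\[
h^{-1}\circ\hat f\circ h\approx\Lambda\quad\text{on }W'.
\]

Now apply Proposition~\ref{prop:kam}(ii) on $W'$, with $\cL=\{0\}$, $\kappa=\delta/|k|$ and
$\sigma=M^{-2}$. Here $Q\epsilon$ grows at most polynomially in $M$. So
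$h^{-1}\circ\hat f\circ h$ is linearized by a map $T_2:(1-M^{-2})W'\to W'$ at a negligible
distance from the identity. By uniqueness of the formal linearization,
\[
\Phi_{\alpha'}=\Phi_\alpha\circ T\circ T_1\circ h\circ T_2\quad\text{on }(1-M^{-2})W',
\]
and this domain lies in $D_{\alpha'}$. Fix a neighborhood $V\Subset V'$ of $C$. Since
$|k|M^{-2}\to0$, the domain contains $V\cap\{|w|\leq\rho\}$ for large $M$. On this set,
\[
T\circ T_1\circ h\circ T_2(z)=ze^{\psi(w(z))v}+o(1).
\]
This proves (II) and (III). \qed

\section{Proof of Theorem A}\label{sec:A}

Fix a typical parameter $\alpha^0$; we will find the required parameter in any given
neighborhood of it. Choose $\eps_0>0$ so that $\overline B_{3\eps_0}\subset D_{\alpha^0}$ and
$|\Phi_{\alpha^0}-\id|<10^{-4}\eps_0$ on this ball. Put $\eta=10^{-3}\eps_0$ and $\pi_1(z)=z_1$.

For $p\in(\CC^*)^2$, let $\nu(p)=(|p_1|^2,|p_2|^2)/|p|^2$, and let $v(p)$ be the corresponding
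vector \eqref{eq:dir}. The function $|z^{\nu(p)}|$ attains its maximum over $\overline B_{|p|}$
exactly on $T_p$. For a triple $\bc=(\alpha,p,A)$ with $A>0$, set
\[
C(\bc)=\overline B_{|p|}\cup\{ze^{tv(p)}:\ z\in T_p,\ -2A\leq t\leq A\}.
\]
We call $\bc$ {\it admissible} if:
\begin{itemize}
\item[(a)] $\alpha$ is typical, and $C(\bc)\subset D_\alpha$;
\item[(b)] $\eps_0/2<|p_1|,|p_2|<3\eps_0/2$;
\item[(c)] $\max_{C(\bc)}|\Phi_\alpha-\id|+7\eps_0A<\eps_0/10$;
\item[(d)] $|\pi_1\Phi_\alpha|<1.001\,\eps_0$ on $T_p$, and
$|\pi_1\Phi_\alpha(pe^{Av(p)})|>1.004\,\eps_0$.
\end{itemize}
In this case $A<1/70$ and $C(\bc)\subset B_{3\eps_0}$, and we put $Y(\bc)=\Phi_\alpha(C(\bc))$.
The triple $(\alpha^0,(\eps_0,\eps_0),1/100)$ is admissible, since $e^{1/200}>1.005$.

\subsection{Construction of a fold}

\begin{prop}\label{prop:fold}
Let $\bc=(\alpha,p,A)$ be admissible. Then there are admissible triples
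$\bc_j=(\alpha_j,p^j,A_j)$ and points $z_j,z_j'\in B_{|p^j|}$ such that:
\begin{itemize}
\item $\alpha_j\to\alpha$, $A_j\to0$, and $|p^j|>|p|$;
\item every neighborhood of $Y(\bc)$ contains $Y(\bc_j)$ for large $j$;
\item $|\Phi_{\alpha_j}(z_j)-\Phi_{\alpha_j}(z'_j)|\to0$, but no connected subset of $Y(\bc_j)$
of diameter at most $\eta$ contains both of these points.
\end{itemize}
\end{prop}

\begin{proof}
Put $r=|p|$ and $\nu=\nu(p)$, and define $\rho$ by $\psi(\rho)=A$. Then $\rho\leq e^A-1<1/5$. For
$|\omega|\leq\rho$ we have $|\psi(\omega)|\leq2A$ and, since $\beta$ is real,
$\operatorname{Re}\psi(\omega)\leq A$. So for $C=\overline B_r$ we have $\Sigma=T_p$ and
$C^\sharp\subset C(\bc)$, and Theorem~\ref{thm:C} applies. We keep its notation.

Choose an open Reinhardt neighborhood $O\Subset D_\alpha$ of $T_p$ such that
$|\pi_1\Phi_\alpha|<1.001\,\eps_0$ on $\overline O$. Then choose $\rho_0\in(0,\rho)$ such that
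$ze^{\psi(\omega)v}\in O$ for $z\in T_p$ and $|\omega|\leq\rho_0$.

\smallskip
{\it The new triple.} On the sphere of radius $s_jr$, the function $\log|w_j|$ is a concave
function $\varphi_j$ of $x=|z_1|^2/|z|^2$. It has the maximum $\log\rho$ at a point $x_j$, and
\[
k_j\cdot v(z)=2x(1-x)\varphi_j'(x).
\]
Let $x_j'<x_j$ satisfy $\varphi_j(x_j')=\log\rho_0$. By \eqref{eq:layer}, both $x_j$ and $x_j'$
tend to $\nu_1$. By concavity,
\[
\varphi_j'(x_j')\geq\frac{\log(\rho/\rho_0)}{x_j-x_j'}\to\infty .
\]
Multiplying $z$ by a scalar $e^{i\vartheta}$ with $|\vartheta|\leq\pi/|k_j|$, we can give
$w_j(z)$ any argument. So there are points $p^j\to p$ on these spheres, with $x=x_j'$ and
$w_j(p^j)=\rho_0$. Put
\[
A_j=\frac{\log(\rho/\rho_0)}{k_j\cdot v(p^j)},\qquad q^j=p^je^{A_jv(p^j)} .
\]
Then $A_j\to0$, $q^j\to p$, and $w_j(q^j)=\rho$. The sets $C(\bc_j)$ converge to $\overline B_r$,
and $|w_j|\leq\rho$ on them. Hence $C(\bc_j)\subset V_j$ for large $j$, which gives (a).
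Condition (b) is clear.

By \eqref{eq:layer}, the sets $h_j(C(\bc_j))$ accumulate only on $C^\sharp\subset C(\bc)$. With
(III), this proves the second assertion. It also proves (c), because
$|h_j-\id|\leq3\eps_0(e^{2A}-1)<7\eps_0A$ on $C(\bc_j)$, and $A_j\to0$. Finally,
$h_j(T_{p^j})\subset O$ for large $j$, and $h_j(q^j)\to pe^{Av}$. This gives (d).

\smallskip
{\it The two points.} Choose $z_j\in B_{s_jr}$ with $z_j\to p$, such that $w_j(z_j)$ is positive
and tends to $\rho$. Put $z_j'=e^{2\pi i/|k_j|}z_j$. Then $w_j(z_j')=w_j(z_j)$, and the images of
both points under $\Phi_{\alpha_j}$ tend to $\Phi_\alpha(pe^{Av})$.

Suppose that, for a large $j$, these images lie in a connected subset of $Y(\bc_j)$ of diameter
at most $\eta$. Its preimage $Z\subset C(\bc_j)$ is connected by Lemma~\ref{lem:ball}. By (d),
\begin{equation}\label{eq:high}
|\pi_1\Phi_{\alpha_j}|>1.003\,\eps_0\quad\text{on }Z .
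\end{equation}
On $\partial O\cap C(\bc_j)$ we have $w_j\to0$, so (III) and \eqref{eq:high} show that $Z$ misses
$\partial O$. Since $z_j\in O$, it follows that $Z\subset O$.

By (c), $Z$ lies in the ball of radius $\eps_0/4$ about $z_j$. This ball misses the axes, so
$\arg w_j$ has a continuous branch on it. The branch which vanishes at $z_j$ equals $2\pi$ at
$z_j'$. Hence $w_j$ is negative at some point of $Z$. Thus $\operatorname{Re}\psi(w_j)$ takes
both signs on $Z$, and vanishes at some $z\in Z$. At this point $h_j(z)\in T_z\subset O$. By
(III), this contradicts \eqref{eq:high}.
\end{proof}

\subsection{Cutting down the domain of convergence}

The folds could be filled in by a part of the Siegel ball which we do not control. The next
statement removes that part.

\begin{prop}\label{prop:cut}
Let $\bc=(\alpha,p,A)$ be admissible, and let $z^*\in(\CC^*)^2$ satisfy
$|z^*|>\max_{C(\bc)}|z|$. Then there is an admissible triple $\bc'=(\alpha',p,A)$, with $\alpha'$
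arbitrarily close to $\alpha$ and $Y(\bc')$ arbitrarily close to $Y(\bc)$, such that
$|u_k(\alpha')(z^*)^k|>4$ for some $k$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:C} with $C=C(\bc)$, $\nu=\nu(z^*)$, and a small $\rho$. Since $s_j>1$, we
have $C\subset V_j$. If $\rho$ is small and $j$ is large, then $\Phi_{\alpha_j}$ is as close as we
wish to $\Phi_\alpha$ on $C$. So $(\alpha_j,p,A)$ is admissible, and it remains to find the
coefficient.

Let $\zeta_j\in s_jC$ satisfy $|w_j(\zeta_j)|=\rho$. These points accumulate only on $\Sigma$, so
they stay away from the axes. Put $k=k_j+e_1$. On $T_{\zeta_j}\subset V_j$, the $y$-coordinate of
$\Phi_\alpha\circ h_j$ is
\[
\sum_iu_i(\alpha)\,z^ie^{(i\cdot v)\psi(w_j(z))},
\]
and the coefficient of $z^k$ in it is $v_1c_j+u_k(\alpha)$. We have $u_k(\alpha)\zeta_j^k\to0$,
since $\zeta_j$ stays in a compact subset of $D_\alpha$. By (III),
\[
|u_k(\alpha_j)\zeta_j^k|=v_1\rho\,|\pi_1\zeta_j|+o(1),
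\]
which is bounded below. On the other hand, $|(z^*)^\nu|>\max_C|z^\nu|$, and so
$|(z^*)^k/\zeta_j^k|\to\infty$.
\end{proof}

\subsection{The limiting Siegel ball is not locally connected}

Let $(z_n^*)$ be a sequence which visits each point of a countable dense subset of $(\CC^*)^2$
infinitely often. We construct admissible triples $\bc_n=(\alpha^n,p^n,A_n)$, decreasing open
sets $\cN_n\ni\alpha^n$ in $\TT^2$, and decreasing open sets $\cO_n\supset Y(\bc_n)$ in $\CC^2$.
We begin with the triple found above, an arbitrarily small $\cN_0$, and $\cO_0=\CC^2$. By
Lemma~\ref{lem:ball}, all the maps $\Phi_\alpha$ with $\alpha\in\cN_0$ are bounded on $D_\alpha$
by one constant.

Step $n\geq1$ has three parts. In each of them, the new parameter is taken in the current set
$\cN$, and the new set $Y$ in the current set $\cO$.

\smallskip
(1) Apply Proposition~\ref{prop:fold}. We obtain a triple $\bc=(\alpha',p^n,A_n)$ with
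$A_n<1/n$, and two points $z_n,z_n'$ in the ball $B_{r_n}$, where $r_n=|p^n|$. Their images
$y_n,y_n'$ under $\Phi_{\alpha'}$ satisfy $|y_n-y_n'|<1/n$.

There is $\delta_n\in(0,1/n)$ such that no connected set of diameter at most $\eta$ in the closed
$\delta_n$-neighborhood of $Y(\bc)$ comes within $\delta_n$ of both $y_n$ and $y_n'$. Otherwise a
Hausdorff limit of such sets would contradict the proposition. Decrease $\cO$ so that it lies in
this neighborhood.

Decrease $\cN$ so that $\Phi_\alpha(z_n)$ and $\Phi_\alpha(z'_n)$ are $\delta_n$-close to $y_n$
and $y_n'$, for every non-resonant $\alpha\in\cN$ with $B_{r_n}\subset D_\alpha$. This is
possible because these maps are uniformly bounded on $B_{r_n}$, and their Taylor coefficients are
continuous at $\alpha'$.

\smallskip
(2) If $|z_n^*|>\max_{C(\bc)}|z|$, apply Proposition~\ref{prop:cut}, and decrease $\cN$ so that
the inequality $|u_k(\alpha)(z_n^*)^k|>4$ holds throughout it. Otherwise leave $\bc$ unchanged.
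Call the resulting triple $\bc_n$.

\smallskip
(3) Put $\cO_n=\cO$. Let $\cN_n\Subset\cN$ be a neighborhood of $\alpha^n$ of diameter less than
$1/n$, on which $\langle l\cdot\alpha\rangle\neq0$ for $0<|l|\leq n$.

\smallskip
The parameters $\alpha^n$ converge to a non-resonant $\alpha\in\bigcap\cN_n$, and the radii $r_n$
increase to a finite limit $r$. By uniform boundedness and convergence of the Taylor
coefficients, $B_r\subset D_\alpha$, and $\Phi_{\alpha^n}\to\Phi_\alpha$ locally uniformly on
$B_r$.

Since $A_n\to0$, we have $\max_{C(\bc_n)}|z|\to r$. So every point of our dense set which lies
outside $\overline B_r$ is treated in (2) at some step. By Lemma~\ref{lem:ball}, it is not in
$D_\alpha$. As $D_\alpha$ is open, $D_\alpha=B_r$. Consequently
\[
\overline\Omega_\alpha=\overline{\Phi_\alpha(B_r)}\subset\overline{\cO}_n\quad\text{for all }n.
\]

The points $\Phi_\alpha(z_n)$ and $\Phi_\alpha(z_n')$ of $\Omega_\alpha$ are less than $3/n$
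apart. By (1), every connected subset of $\overline\Omega_\alpha$ containing both has diameter
greater than $\eta$. In a locally connected compact metric space, sufficiently close points lie
in a small connected set. Hence $\overline\Omega_\alpha$ is not locally connected.

Finally, suppose that $\partial\Omega_\alpha$ were locally connected. Join the same two points by
a segment. If it meets $\partial\Omega_\alpha$, replace its part between the first and the last
point of intersection by a small connected subset of $\partial\Omega_\alpha$. For large $n$, this
gives a connected subset of $\overline\Omega_\alpha$ of diameter less than $\eta$ which contains
both points, a contradiction.

Typical parameters are dense, and $\cN_0$ was arbitrarily small. This completes the proof of
Theorem~\ref{thm:A}. \qed

\end{document}
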